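\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Ee}{\mathbf{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcS}{\mathcal{S}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
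\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Higher rank Rankin--Selberg coefficients in progressions to smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\pi'$ be cuspidal automorphic representations of level $1$ of $\GL_m$ and $\GL_n$, where $m>n\geq 2$. We prove that, for every smooth squarefree modulus and every invertible residue class, the coefficients of $L(\pi\times\pi',s)$ have a level of distribution larger than the exponent $2/(mn+1)$ given by Deligne's bound. For $\GL_3\times\GL_2$ any level below $2/7+1/2079$ is admissible. The result is unconditional.
\end{abstract}

\maketitle

\section{Introduction}

A number of recent works show that the coefficients of an automorphic $L$-function do not correlate with periodic functions of algebraic origin. Let $\sum_{r\geq1}\lambda(r)r^{-s}$ be such an $L$-function, of degree $d$, let $K$ be a bounded function modulo $q$, and let $V\in C_c^\infty(\Rr_{>0})$. One asks for a power saving in
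\begin{equation}\label{SV}
S_V(K;X)=\sum_{r\geq 1}\lambda(r)K(r)V\Bigl(\frac rX\Bigr).
\end{equation}
For trace functions, the functional equation usually gives one when $X\geq q^{d/2+\delta}$. Shorter sums have been treated in low rank, for $q$ prime:
\begin{itemize}
\item by Fouvry, Kowalski and Michel \cite{FKM} for $\GL_2$, when $X\geq q^{3/4+\delta}$;
\item by Kowalski, Lin, Michel and Sawin \cite{KLMS} for $\GL_3$, when $X\geq q^{4/3+\delta}$;
\item by Lin, Michel and Sawin \cite{LMS} for $\GL_3\times\GL_2$, when $X\geq q^{11/4+\delta}$.
\end{itemize}
Composite moduli are studied, in the same ranks, by Lin and Michel \cite{LM} and by Sun and Yu \cite{SY}.

\subsection{Large arithmetic progressions}

For $(a,q)=1$, put
$$
\Delta(X,a;q)=\sum_{r\equiv a\bmod q}\lambda(r)V\Bigl(\frac rX\Bigr)-\frac1{\varphi(q)}\sum_{(r,q)=1}\lambda(r)V\Bigl(\frac rX\Bigr).
$$
Duality turns this into a sum \eqref{SV} of length $q^d/X$ in which $K$ is a hyper-Kloosterman sum $\Kl_d$. Deligne's bound then saves a power over $X/q$ for $q\leq X^{2/(d+1)-\delta}$. The exponent $2/(d+1)$ is the \emph{standard level of distribution}. To exceed it one needs cancellation in \eqref{SV} at length $q^{(d-1)/2}$, the \emph{a.p.\ range}, which the three results listed above do not reach.

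The standard level has been exceeded for the ternary divisor function by Friedlander and Iwaniec \cite{FI}, for $1\star\lambda_f$ by Kowalski, Michel and Sawin \cite{KMS}, and for $1\star\lambda_\pi$ with $\pi$ on $\GL_3$ by Kowalski, Lin and Michel \cite{KLM}. See \cite{YZ,Zhu} for smooth and prime power moduli. All these proofs start from a factorization of the $L$-function, and \cite{KLM} points out the difficulty of the cuspidal case. Our result needs no such factorization, and it holds in arbitrarily large degree.

\begin{theorem}\label{main}
Let $m>n\geq2$. Let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $\GL_{m,\Qq}$ and $\GL_{n,\Qq}$ of level $1$, and write $L(\pi\times\pi',s)=\sum_r\lambda(r)r^{-s}$. Set
$$
\theta_{m,n}=\frac{2}{mn+1-\kappa},\qquad \kappa=\frac{mn-2m+1}{(2m-1)(6m-1)}>0 .
$$
For every $\eta>0$ there is $\delta>0$ with the following property. If $q\leq X^{\theta_{m,n}-\eta}$ is squarefree and has no prime factor larger than $X^\delta$, then for every $a$ coprime to $q$
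$$
\Delta(X,a;q)\ll_{\pi,\pi',V,\eta}(X/q)^{1-\delta}.
$$
\end{theorem}

There is no average over $q$ or $a$, and the Ramanujan conjecture is not assumed.

\begin{remark}
We have $\theta_{3,2}=85/297=2/7+1/2079$. Unless $\pi$ is a twist of the symmetric square of $\pi'$, the $\lambda(r)$ are then the coefficients of a \emph{cuspidal} representation of $\GL_6$ \cite{KS,RW}. The closest earlier result is that of Lin and Sun \cite{LS}, who passed the archimedean analogue of this barrier for $\GL_3\times\GL_2$ by the delta method.

By \cite{Ram}, the case $(m,n)=(4,2)$ covers the triple product $L$-function of three distinct Hecke cusp forms of level $1$, with $\theta_{4,2}=161/724>2/9$.
\end{remark}

\begin{remark}
The theorem says nothing about prime moduli, about $m=n$, or about $n=1$. In particular, we do not settle the question raised in \cite{KLM} for cusp forms on $\GL_3$.
\end{remark}

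\subsection{Factorable moduli}

We use the factorization of $q$ in place of a factorization of $\lambda$. For $q$ squarefree and $C\geq1$, call $K$ \emph{$C$-admissible} if $K=\prod_{p\mid q}K_p$, where $K_p$ is a function on $\Fp$ vanishing at $0$ and
$$
\|K_p\|_\infty\leq C,\qquad \Bigl|\sum_{x\in\Fp^\times}K_p(x)\chi(x)\Bigr|\leq Cp^{1/2}\quad\text{for every character $\chi$ of $\Fp^\times$.}
$$
From now on $\lambda$ is as in Theorem \ref{main}, and
$$
d=mn,\qquad \beta=\frac{mn(m-1)}{2m-1}=\frac{d-1}2-\frac{mn-2m+1}{4m-2}.
$$
Since $\beta<(d-1)/2$, the next theorem goes below the a.p.\ range.

\begin{theorem}\label{twist}
Let $y\geq 2$, let $q$ be squarefree with all prime factors at most $y$, and let $K$ be $C$-admissible modulo $q$. For $X\geq1$ and $\eps>0$,
$$
S_V(K;X)\ll_{\pi,\pi',V,C,\eps}(qX)^\eps y^mX\Bigl(\Bigl(\frac{q^\beta}X\Bigr)^{1/(6m)}+q^{-n/(4m-2)}\Bigr).
$$
\end{theorem}

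Here is the idea. We write $q=q_0q_1q_2q_3$ and express $S_V(K;X)$ as the Rankin--Selberg period \cite{JPSS} of a form in $\pi$ of level $q_0q_1q_2$. The group over which we integrate fixes a covector. The period therefore sees only those lattices, with a marked vector $\xi$, that have a short covector $w$ in a prescribed class modulo $q_0q_1q_2$. This condition defines a positive operator $A_\xi$ on a tensor product of three spaces, attached to $q_0$, $q_1$ and $q_2$.

Being short, $w$ is determined by its class modulo $q_1$, and also by its class modulo $q_2$. To compare $A_\xi$ with $A_{\xi'}$ we read the first covector modulo $q_1$ and the second modulo $q_2$. Their almost orthogonality then follows from a weak estimate modulo $q_0$, which comes from counting dimensions. No algebraic geometry enters the proof of Theorem \ref{twist}.

\begin{remark}
The use of periods with well-chosen test vectors follows Venkatesh \cite{Ven} and, in higher rank, Nelson \cite{Nel}. Taking a divisor of $q$ as the level is a form of Munshi's conductor lowering \cite{Mun}. The use of several factors of $q$ goes back to Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}. Lemma \ref{tensor} is in the spirit of the no-cloning principle of quantum information theory.
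\end{remark}

We use freely the standard theory of $L(\pi\times\pi',s)$, for which see \cite{JS,JPSS,Cog}. In particular the series converges absolutely for $\Re s>1$, which gives the trivial bound $S_V(K;X)\ll (qX)^{\eps}X$.

We also use the theorem of Dixmier and Malliavin \cite{DM}. It says that a smooth vector in a Fr\'echet representation of a Lie group is a finite sum of convolutions of smooth vectors by test functions, which may be taken supported near the identity. Likewise, a test function is a finite sum of convolutions of two test functions.

\section{Proof of Theorem \ref{main}}

We assume Theorem \ref{twist}, and apply it to the contragredients of $\pi$ and $\pi'$ with $y=\max(2,X^\delta)$. For $c\mid q$, $c>1$, $(b,c)=1$ and $Y>0$, put
$$
\Sigma(c,b,Y)=\frac1{\varphi(c)}\sideset{}{^*}\sum_{\chi\bmod c}\ov\chi(b)\sum_{r}\lambda(r)\chi(r)V\Bigl(\frac rY\Bigr),
$$
where the star restricts to primitive characters. The twisted $L$-functions are entire and satisfy
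$$
L(\pi\times\pi'\times\chi,1-s)=\omega\,\eps_\chi^d\,c^{d(s-1/2)}\gamma_\pm(s)L(\ov\pi\times\ov\pi'\times\ov\chi,s).
$$
Here $\eps_\chi$ is the normalized Gauss sum, $\pm$ is the sign of $\chi(-1)$, the number $\omega$ has modulus $1$ and depends only on $c$ and this sign, and $\gamma_\pm$ is a fixed quotient of Gamma factors. Set
$$
K_b(r)=\frac{c^{1/2}}{\varphi(c)}\sideset{}{^*}\sum_{\chi\bmod c}\eps_\chi^d\,\ov\chi(br),\qquad \mathcal D_b(s)=\sum_r\frac{\ov{\lambda(r)}K_b(r)}{r^s}.
$$
The factor of $K_b$ at $p\mid c$ is a multiplicative translate of $\Kl_d(\cdot\,;p)$, minus its mean value on $\Fp^\times$. By Deligne's bound, $K_b$ is $(d+1)$-admissible.

Fix $0<\sigma<1/(6m)$ such that $\gamma_\pm$ has no pole on the line $\Re s=1-\sigma$. Mellin inversion gives
\begin{equation}\label{mellin}
\Sigma(c,b,Y)\ll c^{(d-1)/2}\Bigl(\frac{Y}{c^d}\Bigr)^{\sigma}\sum_\pm\int_{(1-\sigma)}\bigl|\widetilde V(1-s)\gamma_\pm(s)\bigl(\mathcal D_b(s)\pm\mathcal D_{-b}(s)\bigr)\bigr|\,|ds|.
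\end{equation}
By Dixmier--Malliavin, $\widetilde V(1-s)$ is a finite sum of products $\widetilde V_1(s)\widetilde V_2(s)$ with fixed $V_1,V_2\in C_c^\infty(\Rr_{>0})$. Let $S(N)=\sum_r\ov{\lambda(r)}K_b(r)V_2(r/N)$. We claim that for all $N>0$
$$
S(N)\ll c^\eps y^mN\min\bigl(1,(c^\beta/N)^{1/(6m)}\bigr).
$$
For $N\leq c^{\beta+3d/(2m-1)}$ this follows from the trivial bound and Theorem \ref{twist}. For larger $N$ the right side is at least $c^{d/2+(5d-n)/(4m-2)}$, while a shift of contour to $\Re s=-\eps$ gives $S(N)\ll c^{(d+1)/2+\eps}$. This proves the claim. Hence, on the line $\Re s=1-\sigma$,
$$
\widetilde V_2(s)\mathcal D_b(s)=\int_0^\infty S(N)N^{-s}\frac{dN}N\ll c^\eps y^mc^{\beta\sigma}.
$$
Since $\widetilde V_1\gamma_\pm$ decays rapidly, \eqref{mellin} yields
\begin{equation}\label{prim}
\Sigma(c,b,Y)\ll c^\eps y^mc^{(d-1)/2}(Yc^{\beta-d})^\sigma.
\end{equation}

Now write $1/L(\pi\times\pi',s)=\sum_l\nu(l)l^{-s}$. Sorting characters by conductor, we get
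$$
\Delta(X,a;q)=\sum_{\substack{ce=q\\ c>1}}\frac1{\varphi(e)}\sum_{l\mid e^d}\nu(l)\,\Sigma(c,a\ov l,X/l).
$$
The absolute values of the Satake parameters of $\pi_p$ are less than $p^{1/2}$, and they form a multiset stable under inversion. The same holds for $\pi'_p$. So each parameter of $\pi_p\times\pi'_p$ is at most $p$ in absolute value, and any subproduct of these parameters is at most $(p^{m/4})^n(p^{n/4})^m=p^{d/2}$. It follows that $\nu(l)\ll q^\eps\min(l,e^{d/2})$, and so $\nu(l)l^{-\sigma}\ll q^\eps e^{(1-\sigma)d/2}$.

When we insert \eqref{prim} with $c=q/e$, the variable $e$ appears with exponent
$$
\frac{(1-\sigma)d}2-1-\frac{d-1}2+\sigma(d-\beta)=-\frac12+\frac{\sigma d}{4m-2}<0.
$$
Therefore
$$
\Delta(X,a;q)\ll q^\eps y^mq^{(d-1)/2}(Xq^{\beta-d})^\sigma .
$$
At $\sigma=1/(6m)$ the right side equals $q^\eps y^m(X/q)(q^{1/\theta_{m,n}}/X)^{1-1/(6m)}$. Theorem \ref{main} follows on taking $\sigma$ close to $1/(6m)$, and $\eps$ and $\delta$ small. \qed

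\section{Proof of Theorem \ref{twist}}

Put $k=m-1$. We write $A\lessapprox B$ if $A\ll_\eps(qX)^\eps B$ for all $\eps>0$. This notation absorbs a bounded factor for each prime dividing $q$. Theorem \ref{twist} will follow from the next statement.

\begin{proposition}\label{prop}
Let $q=q_0q_1q_2q_3$ be squarefree with $q_3>1$, and let $K$ be $C$-admissible modulo $q$. Put
$$
T=q_0q_1q_2,\qquad R=X^{1/m}T^{-k/2},\qquad B=q^nT^{-k},
$$
and suppose that
\begin{equation}\label{hyp}
R\geq q_0^{3/2},\qquad \min(q_1,q_2)\geq q_0B/R .
\end{equation}
Then $S_V(K;X)\lessapprox Xq_0^{-1/4}$.
\end{proposition}

In proving it we may assume that $q_0$ is large.

Let $G_j=\GL_j$, embedded in larger groups in the upper left corner. Let $N_j$ be its upper unipotent subgroup, and $P_j$ the subgroup of matrices with last row $e_j=(0,\dots,0,1)$. We omit the index when $j=m$. For a column $z$ of length $n$, let $u(z)=\left(\begin{smallmatrix}1_n&z\\0&1\end{smallmatrix}\right)\in P_{n+1}$. Let $U\subset N$ consist of the matrices whose upper left block of size $n+1$ is the identity, and put
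$$
L=UG_n\ \subset\ M=UP_{n+1}\ \subset\ P .
$$
Let $\ee$ be the $(n+1)$-st standard column vector of length $m$. Then $L$ is the stabilizer of $\ee$ in $M$.

We write $[H]=H(\Qq)\bs H(\Aa)$. The standard character of $\Aa/\Qq$ is $\psi$, and so is the character it defines on $N_j$. The groups $[N_j]$, $N_j(\Zz_p)$ and $G_j(\Zz_p)$ have volume $1$, and $P(\Aa)$ carries right Haar measure. In Iwasawa coordinates the measure on $N_j\bs G_j$ is $\delta_j(t)^{-1}dt\,dx$, where $\delta_j(t)=\prod_{i<l}|t_i/t_l|$. The kernel of $G_j(\Zz_p)\to G_j(\Fp)$ is $G_j[p]$, and $\Ee$ denotes an average over a finite group. Finally, put
$$
D_j=T^{j(j-1)/2},\qquad c_j=T^{(j^3-j)/6}=c_{j-1}D_j .
$$
In statements about a single prime $p$, we replace $T$ by $p$ in these two definitions.

\subsection{Test vectors}

We realize $\pi$ and $\pi'$ in their Whittaker models for $\psi$ and $\ov\psi$ respectively. At a prime $p$, the spherical vector $W^\circ$ is normalized by $W^\circ(1)=1$. In rank $j$, the norm $\|W\|^2=\int_{N_{j-1}\bs G_{j-1}}|W|^2$ is $G_j(\Qq_p)$-invariant, by Bernstein's theorem \cite{Ber}. The following vector is a variant of one introduced by Howe.

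\begin{lemma}\label{howe}
Consider the $\psi$-Whittaker model of an unramified generic representation of $G_j(\Qq_p)$. Let $t$ be diagonal with $|t_i/t_{i+1}|=p$ for all $i$, and put $J=tG_j[p]t^{-1}$ and $N'=tN_j(\Zz_p)t^{-1}$. There is a $J$-invariant vector $W^\flat$ with $W^\flat(1)=1$, on which $N'$ acts by $\psi$, and whose restriction to $P_j$ is supported on $N_j(J\cap P_j)$.
\end{lemma}

\begin{proof}
The group $J^-$ of lower triangular elements of $J$ lies in $G_j(\Zz_p)$, and $J=(J\cap N_j)J^-$. The character $\psi$ of $N'$ extends to a character of $N'J=N'J^-$ that is trivial on $J$. Let $W^\flat$ be the projection of $W^\circ$ to this character. Then $W^\flat(g)$ is the average of $\ov\psi(\nu)W^\circ(g\nu)$ over $\nu\in N'$, so $W^\flat(1)=1$.

Suppose that $h\in G_l$, with $l<j$, and that $W^\flat(h)\neq0$. Comparing the left and right actions of the $(l+1)$-st column of $N'$ gives
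$$
e_lh\in e_l+(p^l\Zz_p,\dots,p\Zz_p)=e_l(J\cap G_l).
$$
Thus $h\in N_lG_{l-1}(J\cap G_l)$, and we conclude by induction on $l$.
\end{proof}

Let $\alpha\in G_k(\Aa)$ and $\alpha'\in G_n(\Aa)$ be equal to
$$
\diag(T^{-k},\dots,T^{-1})\qquad\text{and}\qquad\diag(T^{1-n},\dots,T^{-1},1)
$$
at the primes dividing $T$, and to $1$ elsewhere. Then $\alpha'^{-1}\alpha$ commutes with $G_n$, and
$$
|\det\alpha|=D_m,\qquad|\det\alpha'|=D_n,\qquad\delta_k(\alpha)=c_k,\qquad\delta_n(\alpha')=c_n.
$$

Let $p\mid T$. As a representation of $G(\Fp)$, the space $\mcH_p=\pi_p^{G[p]}$ is induced from the trivial character of the Borel subgroup, so $\dim\mcH_p\ll D_m$. Let $\mcK_p\subset\mcH_p$ be spanned by the $P(\Zz_p)$-translates of $W^\flat(\cdot\,\alpha^{-1})$, and put $\psi_\alpha(\nu)=\psi(\alpha\nu\alpha^{-1})$. By Lemma \ref{howe}, the restriction to $P$ of any $W\in\mcK_p$ is supported on $N\alpha P(\Zz_p)$. The formula $f(x)=W(\alpha x)$ identifies
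\begin{equation}\label{kir}
\mcK_p=\Ind_{N(\Fp)}^{P(\Fp)}\psi_\alpha,\qquad \|W\|^2=c_k^{-1}\Ee|f|^2 .
\end{equation}

For $\pi'_p$, put $\mcB(x)=W'^\flat(\alpha'x\alpha'^{-1})$, a function on $G_n(\Fp)$. The only generic constituent of $(\pi'_p)^{G_n[p]}$ is the Steinberg representation $\St_n$. It occurs once, has dimension $D_n$, and has a unique Whittaker vector up to scalars. So $\mcB$ is the matrix coefficient of a unit vector of $\St_n$, and $\Ee|\mcB|^2=1/D_n$. Let $f_p\in\mcK_p$ be the function supported on $M(\Fp)$ that equals $\ov\mcB$ on $G_n(\Fp)$.

We also record the Rankin--Selberg bound. Consider $\pi$ or $\pi'$, of rank $j$. Let $W$ be the product of a fixed smooth vector at infinity, of a vector $v$ at the primes $p\mid T$ that is fixed by each $G_j[p]$, and of $W^\circ$ elsewhere. Put $\Phi_0(x)=(1+\|x_\infty\|)^{-A}\mathbf 1_{\widehat\Zz^j}(x_{\rm fin})$, with $A$ large and fixed. Then
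\begin{equation}\label{RS}
\int_{N_j(\Aa)\bs G_j(\Aa)}|W(g)|^2\Phi_0(e_jg)|\det g|^{1+\eps}dg\ll T^{O(\eps)}\|v\|^2 .
\end{equation}
Indeed, the archimedean integral converges, and the primes not dividing $T$ give a convergent Euler product \cite{JS}. At $p\mid T$ the integrand is supported on $|\det g|\leq D_j$. With exponent $1$ in place of $1+\eps$, the local integral is $(1-p^{-j})^{-1}$ times the square of the norm, by the Iwasawa decomposition and the invariance of that norm. The Euler factors are at least $1$, so \eqref{RS} still holds if the places dividing $q_3$ are omitted.

\subsection{The sum as a period}

By Dixmier--Malliavin we may assume that
$$
V(x)=\int_0^\infty V_0(t/x)\Omega(t)\frac{dt}t,\qquad V_0,\Omega\in C_c^\infty(\Rr_{>0}).
$$
Fix a smooth vector $W'_\infty$ with $W'_\infty(1)\neq0$. By a theorem of Jacquet \cite{Jac}, every function in $C_c^\infty(N(\Rr)\bs P(\Rr),\psi)$ is the restriction of a smooth vector $W_\infty$ of $\pi_\infty$. So we may prescribe $W_\infty$ on $G_n(\Rr)$ to be $\ov{W'_\infty}$ times any test function on $N_n(\Rr)\bs G_n(\Rr)$. We take it supported on $\det h>0$, and such that the determinant maps the measure $W_\infty(h)W'_\infty(h)|\det h|^{(n-m)/2}dh$ to $\Omega(t)\,dt/t$.

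For an idele $x$, let $\langle x\rangle_p\in\Fp^\times$ be the inverse of the reduction modulo $p$ of the last component of $x$ in $\Aa^\times=\Qq^\times\times\Rr_{>0}\times\widehat\Zz^\times$. We define four functions.
\begin{itemize}
\item For $b\in(\Zz/T\Zz)^\times$, let $\phi^b\in\pi$ have local vectors $W_\infty$ at infinity, $x\mapsto K_p(b\det x)f_p(x)$ in $\mcK_p$ at $p\mid T$, and $W^\circ$ elsewhere. Put $\phi(g)=\phi^b(g)$ with $b=(\langle\det g\rangle_p)_{p\mid T}$.
\item Let $\Psi\in\pi'$ be the form whose Whittaker function $W'$ has components $W'_\infty$ at infinity, $W'^\flat$ at every $p\mid q$, and $W'^\circ$ elsewhere.
\item Let $\Phi(x)=\prod_{p\mid q_3}\operatorname{vol}(N_n\bs N_nJ_p)^{-1}\mathbf 1_{e_nJ_p}(x_p)$, where $J_p\subset G_n(\Qq_p)$ is the group of Lemma \ref{howe}.
\item Let $F(h)=V_0(X|\det h|)\,|\det h|^{(n-m)/2}\prod_{p\mid q_3}K_p(\langle\det h\rangle_p)$.
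\end{itemize}

Let $P[T]$ be the kernel of $P(\widehat\Zz)\to P(\Zz/T\Zz)$. Let $\Theta$ be a right $P[T]$-invariant function on $[P]$ that is bounded together with its derivatives along $P(\Rr)$, for instance $\Theta=\phi$. Put $W_\Theta(g)=\int_{[N]}\Theta(\nu g)\ov\psi(\nu)d\nu$ and
\begin{equation}\label{Z}
Z(\Theta)=\int_{N_n(\Aa)\bs G_n(\Aa)}W_\Theta(h\alpha)W'(h)\Phi(e_nh)F(h)\,dh .
\end{equation}
At $p\mid q_3$ the integrand is supported on $N_nJ_p=N_nJ_p^-$, by Lemma \ref{howe}, and it is right $J_p^-$-invariant. So \emph{we may drop $\Phi$ from \eqref{Z} and set $h_p=1$ for all $p\mid q_3$.}

Let us compute $Z(\phi)$. For $p\nmid q$, the integral of $W^\circ W'^\circ|\det|^{(n-m)/2}$ over $|\det h|=p^{-i}$ is $\lambda(p^i)$. For $p\mid T$, only $h_p\in N_n\alpha'x\alpha'^{-1}$ with $x\in G_n(\Zz_p)$ contributes. If $\prod_{l\nmid q}|\det h_l|_l=1/r$, then $\langle\det h\rangle_p$ equals $r$ for $p\mid q_3$, and equals $r/\det x$ for $p\mid T$. The integral at $p\mid T$ is therefore $K_p(r)c_n^{-1}\Ee|\mcB|^2$. The archimedean integral is $V(r/X)$. Thus
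\begin{equation}\label{ZS}
Z(\phi)=(c_nD_n)^{-1}S_V(K;X).
\end{equation}

Next we fold up \eqref{Z}. For a row $\zeta\in\Qq^n$, put
$$
\Theta_\zeta(g)=\int_{(\Qq\bs\Aa)^n}\int_{[U]}\Theta(\nu u(z)g)\ov\psi(\nu)\ov\psi(\zeta z)\,d\nu\,dz .
$$
We have $\Theta_{e_n\gamma}(g)=\Theta_{e_n}(\gamma g)$ for $\gamma\in G_n(\Qq)$, and $\Psi(h)=\sum_{\gamma\in N_n(\Qq)\bs P_n(\Qq)}W'(\gamma h)$. The usual unfolding, which needs the cuspidality of $\Psi$ only, gives
$$
Z(\Theta)=\int_{[G_n]}\Psi(h)F(h)\sum_{\zeta\neq0}\Theta_\zeta(h\alpha)\Phi(\zeta h)\,dh .
$$
It converges absolutely, because $\Theta_\zeta(h\alpha)$ decays rapidly in $\zeta h$ and $F$ confines $|\det h|$ to a compact set.

As $q_3>1$, we have $\Phi(0)=0$, so the term $\zeta=0$ may be added. Write $\Phi(x)=\int\widehat\Phi(z)\psi(xz)dz$, where $z$ runs over $\prod_{p\mid q_3}p^{-n}\Zz_p^n$. Summing the Fourier series in $\zeta$, we find
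\begin{equation}\label{fold}
Z(\Theta)=\int_{[G_n]}\Psi(h)F(h)\int\widehat\Phi(z)\int_{[U]}\Theta(\nu h\,u(z)\alpha)\ov\psi(\nu)\,d\nu\,dz\,dh .
\end{equation}

\subsection{Restriction to a small set}

For $f\in C_c^\infty(P(\Rr))$ write $(\Theta*f)(g)=\int\Theta(g\omega)f(\omega)d\omega$.

\begin{lemma}\label{cauchy}
Fix $f$. For every bounded measurable right $P[T]$-invariant function $\Theta$ on $[P]$,
$$
|c_nD_nZ(\Theta*f)|^2\lessapprox X^2\frac{c_m}{T^n}\int_{g\in[P],\ |\det g|\asymp R^{-m}}|\Theta(g)|^2dg .
$$
\end{lemma}

\begin{proof}
Right translation by $u(z)$ multiplies $W_{\Theta*f}(h\alpha)$ by a character of $z$. We integrate by parts in $z$ at infinity, and use the $P[T]$-invariance at the finite places. For a fixed compact set $\mathcal C\subset P(\Rr)$, this gives
$$
|W_{\Theta*f}(h\alpha)|^2\ll\Phi_0(e_nh\alpha')\int_{\mathcal C}|W_\Theta(h\alpha\omega)|^2d\omega .
$$
By Cauchy--Schwarz, $|Z(\Theta*f)|^2\lessapprox X^{m-n}I_1I_2$, where
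$$
I_1=\int|W'(h)|^2\Phi_0(e_nh\alpha')\,dh,\qquad I_2=\int\!\!\int_{\mathcal C}|W_\Theta(h\alpha\omega)|^2d\omega\,dh .
$$
In both integrals $|\det h|\asymp1/X$, and the places dividing $q_3$ are omitted.

In $I_1$ put $g=h\alpha'$, so that $|\det g|\asymp D_n/X$. By the analogue of \eqref{kir} for $\pi'_p$, the vector $W'^\flat(\cdot\,\alpha'^{-1})$ has squared norm $c_{n-1}^{-1}[P_n(\Fp):N_n(\Fp)]^{-1}\asymp c_n^{-1}$. So \eqref{RS} gives
$$
I_1\lessapprox X/(c_nD_n).
$$

In $I_2$ write $h\alpha'=tx$ modulo $N_n$, with $t$ diagonal and $x$ in the maximal compact subgroup. Then $h\alpha=t'x$ with $t'=t\alpha'^{-1}\alpha$, and
$$
\delta_n(t)^{-1}=\delta_k(t')^{-1}|\det h|^{k-n}c_k/c_n,\qquad|\det t'|\asymp D_m/X=R^{-m}.
$$
We compare $I_2$ with the integral of $|W_\Theta|^2$ over $N_k(\Aa)\bs G_k(\Aa)$, place by place. At infinity, the Iwasawa decomposition of $x\omega$ shows that the loss is bounded. At $p\nmid T$ there is no loss. At $p\mid T$, replacing the average over $G_n(\Zz_p)$ by the average over $G_k(\Zz_p)$ loses at most
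$$
\frac{[G_k(\Fp):N_k(\Fp)]}{[G_n(\Fp):N_n(\Fp)]}=\prod_{n<i\leq k}(p^i-1)\leq\frac{D_m}{D_{n+1}}.
$$
Hence
$$
I_2\ll X^{n-k}\frac{c_m}{c_{n+1}}\int_{N_k(\Aa)\bs G_k(\Aa)}|W_\Theta|^2\leq X^{n-k}\frac{c_m}{c_{n+1}}\int_{[P]}|\Theta|^2,
$$
both integrals being restricted to $|\det|\asymp R^{-m}$. The last step is Bessel's inequality, applied to the columns of $N$ from right to left. The lemma follows since $c_{n+1}=c_nD_nT^n$.
\end{proof}

For $\Theta=\phi$ this recovers only the trivial bound. The gain comes from first cutting off $\phi$.

By Dixmier--Malliavin applied to $W_\infty$, we can write $\phi$ as a fixed finite sum of terms $\phi_1*f$. Here $f$ is supported in the identity component $P(\Rr)^+$, and $\phi_1$ is defined like $\phi$ from another smooth vector at infinity. Let $E\subset[P]$ be the set of $g$ such that $g^{-1}\Qq^m$ meets
\begin{equation}\label{box}
\{\|x_\infty\|\leq C_1\}\times\prod_{p\mid T}T^{k-n}(\ee+p\Zz_p^m)\times\prod_{p\mid q_3}p^{-n}\Zz_p^m\times\prod_{p\nmid q}\Zz_p^m .
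\end{equation}
This set is right $P[T]$-invariant. Recall that $L$ fixes $\ee$, and note that $\alpha^{-1}\ee=T^{k-n}\ee$ at $p\mid T$. So, for a large constant $C_1$, the set $E$ contains every point $\nu h\,u(z)\alpha\omega$ with $\nu,h,z$ as in \eqref{fold} and $\omega$ in the support of $f$. Therefore $Z(\phi_1*f)=Z((\phi_1\mathbf 1_E)*f)$. By \eqref{ZS} and Lemma \ref{cauchy}, for one of the functions $\phi_1$ we have
\begin{equation}\label{mass}
|S_V(K;X)|^2\lessapprox X^2\frac{c_m}{T^n}\int_{g\in E,\ |\det g|\asymp R^{-m}}|\phi_1(g)|^2dg .
\end{equation}

\subsection{Reduction to a sum of operators}\label{ops}

Let $p\mid T$. Up to \eqref{avg}, all groups are taken over $\Fp$. For a function $Y$ on $\Fp^\times$, let $[Y]$ be multiplication by $Y\circ\det$ on $\mcK_p$. For $x\in P$,
\begin{equation}\label{dilate}
x[Y]x^{-1}=[Y(\det x\,\cdot)].
\end{equation}
Operators on $\mcK_p$ are extended by zero on its orthogonal complement in $\mcH_p$.

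Let $\mathcal G\subset\mcK_p$ be the space of functions supported on $M$. Then $\mcK_p$ is the orthogonal sum of the spaces $x\mathcal G$ for $x\in P/M$. On $\mathcal G$ the group $U$ acts by a character, and $P_{n+1}$ acts by the irreducible representation $\Ind_{N_{n+1}}^{P_{n+1}}\psi_\alpha$, of dimension $\prod_{i\leq n}(p^i-1)$. The $L$-translates of $f_p$ span a subspace $\mcS\subset\mathcal G$, isomorphic to $\St_n$ under $G_n$. Writing $\pr$ for orthogonal projections, Schur's lemma gives
\begin{equation}\label{frame}
\sum_{z\in\Fp^n}\pr_{u(z)\mcS}=\frac{p^nD_n}{\dim\mathcal G}\pr_{\mathcal G}\leq4\pr_{\mathcal G}.
\end{equation}
For a column $w\in\Fp^m$ define
$$
Q_p(w)=\sum_{x\in P/L,\ x\ee=w}\pr_{x\mcS},\qquad \Pi_p(w)=[K_p]\,Q_p(w)\,[K_p]^* .
$$
Since $L$ is the stabilizer of $\ee$ in $M$, the spaces $x\mcS$ in this sum lie in distinct spaces $x\mathcal G$. So $Q_p(w)$ is a projection. By \eqref{frame},
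\begin{equation}\label{povm}
\Pi_p(w)\geq0,\qquad\sum_{w\in\Fp^m}\Pi_p(w)\leq4C^2 .
\end{equation}
Moreover $x\Pi_p(w)x^{-1}=\Pi_p(xw)$ if $x\in P$ and $\det x=1$.

Put $v_x=[K_p]xf_p$. By Schur's lemma for $L$ acting on $\mcS$,
\begin{equation}\label{avg}
\Ee_{x\in P}\,\mathbf 1_{x\ee=w}\,v_xv_x^*=\frac{\|f_p\|^2}{D_n[P:L]}\,\Pi_p(w),\qquad \frac{\|f_p\|^2}{D_n[P:L]}\asymp\frac{p^n}{c_mD_m}.
\end{equation}
For the last estimate we used $\|f_p\|^{-2}=c_kD_n[P:M]$, $[P:L]=p^n[P:M]$ and $[P:M]\asymp D_m/(p^nD_n)$.

We return to the global setting. Let $\mcH=\bigotimes_{p\mid T}\mcH_p$, $\Pi=\bigotimes_{p\mid T}\Pi_p$, $\Gamma=\SL_m(\Zz)$ and $\Gamma_P=\Gamma\cap P$. For $v\in\mcH$, let $\phi_v\in\pi$ have local vector $v$ at $T$, the vector of $\phi_1$ at infinity, and $W^\circ$ elsewhere. Define $\ell:G(\Rr)^+\to\mcH$ by
$$
\langle v,\ell(g)\rangle=\phi_v(g).
$$
The automorphy of $\pi$ gives $\ell(\gamma g)=\gamma\ell(g)$ for $\gamma\in\Gamma$. Positive scalars multiply $\ell$ by numbers of modulus $1$.

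We have $[P]=\Gamma_P\bs(P(\Rr)^+\times P(\widehat\Zz))$. At the point $(g,x)$ the symbol $\langle\det\rangle_p$ equals $1/\det x_p$. So \eqref{dilate} gives $\phi_1(g,x)=\langle\bigotimes_{p\mid T}v_{x_p},\ell(g)\rangle$.

Suppose $(g,x)\in E$, and multiply the rational vector given by \eqref{box} by $q_3^nT^{n-k}=B$. We obtain $w\in\Zz^m$ with
$$
\|g^{-1}w\|\leq C_1B,\qquad w\equiv q_3^nx\ee \pmod T .
$$
For $g\in G(\Rr)^+$, let $A(g)$ be the sum of $\Pi(\ov{q_3}^{\,n}w)$ over the classes $w$ modulo $T$ that contain a vector with $\|g^{-1}w\|\leq C_1B$. By \eqref{mass} and \eqref{avg},
$$
|S_V(K;X)|^2\lessapprox\frac{X^2}{D_m}\int_{\Gamma_P\bs P(\Rr)^+,\ \det g\asymp R^{-m}}\langle A(g)\ell(g),\ell(g)\rangle\,dg .
$$

Apply Sobolev's inequality to $\omega\mapsto A(g)^{1/2}\ell(g\omega)$ on a fixed neighbourhood of $1$ in $G(\Rr)$. This enlarges $C_1$, and replaces the vector at infinity by finitely many of its derivatives; we keep the notation $\ell$ for the one that contributes most. It turns the integral into one over $\Gamma_P\bs G(\Rr)^+$, restricted to $\|e_mg\|\ll1$. By the Iwasawa decomposition, the new measure is $\ll(\det g)\,dg$.

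The cosets $\Gamma_P\gamma$ in $\Gamma$ correspond to the primitive rows $\xi=e_m\gamma\in\Zz^m$. Put
$$
\Pi_p(\xi,w)=\gamma^{-1}\Pi_p(\ov{q_3}^{\,n}\gamma w)\gamma .
$$
Folding the integral and replacing $g$ by $g/R$, we obtain
\begin{equation}\label{reduced}
|S_V(K;X)|^2\lessapprox\frac{X^2}{D_mR^m}\int_{\Gamma\bs G(\Rr)^+,\ \det g\asymp1}\ \Bigl\|\sum_{\|\xi g\|\ll R}A_\xi\Bigr\|\,\|\ell(g)\|^2dg .
\end{equation}
Here $A_\xi=\sum_w\bigotimes_{p\mid T}\Pi_p(\xi,w)$, where $w$ runs over the classes modulo $T$ that contain a vector with $\|g^{-1}w\|\ll B/R$. By \eqref{povm}, $\|A_\xi\|\lessapprox1$.

Let $\rho(g)=\rho_1\leq\dots\leq\rho_m$ be the successive minima of the lattice $\Zz^mg$. Their product is $\asymp1$. For $0<\rho\ll1$ we claim that
\begin{equation}\label{cusp}
\int_{\Gamma\bs G(\Rr)^+,\ \det g\asymp1,\ \rho(g)\leq\rho}\|\ell(g)\|^2dg\lessapprox\rho^mD_m .
\end{equation}
Indeed, after rescaling $g$ by $1/\rho$, the left side is
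$$
\ll\rho^m\int_{\Gamma\bs G(\Rr)^+}\|\ell(g)\|^2\sum_{0\neq\xi\in\Zz^m}(1+\|\xi g\|)^{-A}(\det g)^{1+\eps}dg .
$$
Now $\|\ell\|^2=\sum_v|\phi_v|^2$, where $v$ runs over an orthonormal basis of $\mcH$. As a function on $[G]$, this sum is right $G(\widehat\Zz)$-invariant. The integral therefore unfolds to a sum of $\dim\mcH\lessapprox D_m$ integrals \eqref{RS}, which proves \eqref{cusp}.

We split \eqref{reduced} according to the size of $\rho(g)$ relative to $\rho_0=q_0^{-1/(2m)}$.

\subsection{The case $\rho(g)<\rho_0$}\label{small}

The number of $\xi$ is $\ll\prod_i(1+R/\rho_i)\ll R^m+R^k\rho(g)^{-k}$. We bound each $A_\xi$ trivially and use \eqref{cusp} on dyadic ranges of $\rho(g)$. This part of the integral in \eqref{reduced} is
$$
\lessapprox D_m(R^m\rho_0^m+R^k\rho_0)\ll D_mR^mq_0^{-1/2}.
$$

\subsection{The case $\rho(g)\geq\rho_0$}\label{large}

We need two lemmas, which are proved at the end of the section.

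\begin{lemma}\label{tensor}
On a tensor product of three finite-dimensional Hilbert spaces, consider finite sums
$$
A=\sum_iA_{0,i}\otimes A_{1,i}\otimes A_{2,i},\qquad A'=\sum_jA'_{0,j}\otimes A'_{1,j}\otimes A'_{2,j},
$$
in which all factors are positive semidefinite. Suppose that $\sum_iA_{s,i}\leq\Lambda$ and $\sum_jA'_{s,j}\leq\Lambda$ for $s=1,2$. Then
$$
\|A^{1/2}A'^{1/2}\|\leq\Lambda^2\max_{i,j}\|A_{0,i}^{1/2}A_{0,j}'^{1/2}\|.
$$
\end{lemma}

\begin{lemma}\label{local}
For $p\mid T$, any $w,w'\in\Fp^m$ and any function $Y$ on $\Fp^\times$,
$$
\|Q_p(w)[Y]Q_p(w')\|\ll_n|\Ee Y|+p^{-1/2}\|Y\|_\infty .
$$
\end{lemma}

Suppose that $\xi'\equiv t\xi$ modulo a prime $p\mid q_0$, and let $\gamma,\gamma'$ correspond to $\xi,\xi'$. Then $\gamma'\gamma^{-1}\equiv tx$ with $x\in P(\Fp)$ and $\det x=t^{-m}$. The centre acts trivially on $\mcH_p$. By \eqref{dilate}, the operator $\gamma\Pi_p(\xi',w')\gamma^{-1}$ is thus of the form $[K_p(t^m\cdot)]Q_p(w'')[K_p(t^m\cdot)]^*$.

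For any operators $a,b$ we have $\|(aa^*)^{1/2}(bb^*)^{1/2}\|=\|a^*b\|$. So Lemma \ref{local} gives, for all $w$ and $w'$,
$$
\|\Pi_p(\xi,w)^{1/2}\Pi_p(\xi',w')^{1/2}\|\ll\mu_p(t):=\bigl|\Ee_{x\in\Fp^\times}\ov{K_p(x)}K_p(t^mx)\bigr|+p^{-1/2}.
$$
By Parseval and admissibility, $\sum_t|\Ee_x\ov{K_p(x)}K_p(tx)|^2\ll1$. The map $t\mapsto t^m$ is at most $m$ to one, so Cauchy--Schwarz gives
\begin{equation}\label{mu}
\sum_{t\in\Fp^\times}\mu_p(t)\ll p^{1/2}.
\end{equation}

In the present case $\rho_m\ll\rho_0^{-k}\leq q_0^{1/2}$. With \eqref{hyp}, this has two consequences.
\begin{itemize}
\item Each class modulo $q_0$ contains $\ll\prod_i(1+R/(q_0\rho_i))\ll(R/q_0)^m$ of the vectors $\xi$.
\item The vectors $w$ with $\|g^{-1}w\|\ll B/R$ are pairwise incongruent modulo $q_1$, and also modulo $q_2$. Indeed, a non-zero $w\in q_s\Zz^m$ has $\|g^{-1}w\|\geq q_s/\rho_m\gg q_0^{1/2}B/R$, and $q_0$ is large.
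\end{itemize}

Group the factors of $\mcH$ according to $T=q_0q_1q_2$. By the second point and \eqref{povm}, Lemma \ref{tensor} applies to $A_\xi$ and $A_{\xi'}$ with $\Lambda\lessapprox1$. Therefore
$$
\|A_\xi^{1/2}A_{\xi'}^{1/2}\|\lessapprox\prod_{p\mid q_0}\mu_p(t)\qquad\text{if }\xi'\equiv t\xi\pmod{q_0}.
$$
Let $\mathcal X$ be the set of our $\xi$ with a given image in $\mathbf P^k(\Zz/q_0\Zz)$. The operator $\sum_{\xi\in\mathcal X}A_\xi$ has the same norm as the block matrix $(A_\xi^{1/2}A_{\xi'}^{1/2})_{\xi,\xi'\in\mathcal X}$. By Schur's test, the first point and \eqref{mu},
$$
\Bigl\|\sum_{\xi\in\mathcal X}A_\xi\Bigr\|\leq\max_{\xi\in\mathcal X}\sum_{\xi'\in\mathcal X}\|A_\xi^{1/2}A_{\xi'}^{1/2}\|\lessapprox(R/q_0)^mq_0^{1/2}.
$$
There are $\lessapprox q_0^k$ sets $\mathcal X$, so $\|\sum_\xi A_\xi\|\lessapprox R^mq_0^{-1/2}$. By \eqref{cusp} with $\rho\asymp1$, this part of the integral in \eqref{reduced} is also $\lessapprox D_mR^mq_0^{-1/2}$.

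\subsection{Collecting the estimates}

Inserting the bounds of \S\ref{small} and \S\ref{large} into \eqref{reduced} gives $|S_V(K;X)|^2\lessapprox X^2q_0^{-1/2}$. This is Proposition \ref{prop}.

To deduce Theorem \ref{twist}, put $\tau=q^{2n/(2m-1)}$, so that $\tau^{mk/2}=q^\beta$ and $\tau^{k+1/2}=q^n$. Let
$$
H=\min\bigl((X/q^\beta)^{2/(3m)},\tau\bigr).
$$
We must show that $S_V(K;X)\lessapprox y^mXH^{-1/4}$. This is trivial unless $H\geq y^{4m}$, which we assume. Then $y^2\leq q^{1/(2m)}$, and so $y^2\tau<q$.

Since all prime factors of $q$ are at most $y$, we can choose in turn coprime divisors $q_0,q_1,q_2$ of $q$ with
$$
Hy^{-4m}\leq q_0\leq Hy^{1-4m},\qquad(\tau/q_0)^{1/2}\leq q_1,q_2\leq y(\tau/q_0)^{1/2}.
$$
Then $\tau\leq T\leq y^2\tau<q$, so $q_3>1$. Moreover
$$
R\geq H^{3/2}y^{-k}\geq q_0^{3/2},\qquad R\min(q_1,q_2)T^k\geq q_0\tau^{k+1/2}=q_0q^n .
$$
So \eqref{hyp} holds, and Proposition \ref{prop} gives the required bound. It remains to prove the two lemmas.

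\begin{proof}[Proof of Lemma \ref{tensor}]
The quantity $\|A^{1/2}A'^{1/2}\|^2=\|A'^{1/2}AA'^{1/2}\|=\|A^{1/2}A'A^{1/2}\|$ increases with $A$ and with $A'$. At the cost of a factor $\Lambda$ in the norm, we may therefore replace every $A_{2,i}$ and every $A'_{1,j}$ by the identity. Then $\|A^{1/2}A'^{1/2}\|$ is the norm of the block matrix with entries
$$
O_{ij}=A_{0,i}^{1/2}A_{0,j}'^{1/2}\otimes A_{1,i}^{1/2}\otimes A_{2,j}'^{1/2}.
$$
Let $\mu$ be the maximum in the statement. For families of vectors $(x_i)$ and $(y_j)$,
$$
\sum_{i,j}|\langle O_{ij}y_j,x_i\rangle|\leq\mu\sum_{i,j}\|A_{1,i}^{1/2}y_j\|\,\|A_{2,j}'^{1/2}x_i\|\leq\mu\Lambda\Bigl(\sum_j\|y_j\|^2\Bigr)^{1/2}\Bigl(\sum_i\|x_i\|^2\Bigr)^{1/2},
$$
by Cauchy--Schwarz and the bounds on $\sum_iA_{1,i}$ and $\sum_jA'_{2,j}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
All groups are over $\Fp$. The three operators preserve each space $x\mathcal G$. On such a space, each of $Q_p(w)$ and $Q_p(w')$ is either zero or the projection onto some $xu(z)\mcS$. After a multiplicative translation of $Y$, it is therefore enough to bound
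$$
O_z=\pr_{\mcS}\,[Y]\,u(z)\pr_{\mcS},\qquad z\in\Fp^n .
$$
For a character $\chi\neq1$ of $\Fp^\times$, the space $[\chi]\mcS\simeq\St_n\otimes\chi$ is not isomorphic to $\mcS$, so it is orthogonal to $\mcS$. Hence $\|O_0\|=|\Ee Y|$.

Now let $z\neq0$. For $h\in\SL_n$ we have $hO_zh^{-1}=O_{hz}$, and $\SL_n$ is transitive on non-zero vectors because $n\geq2$. By \eqref{frame}, the squares of the Hilbert--Schmidt norms of all the $O_z$ add up to at most $4D_n\|Y\|_\infty^2$. Thus
\begin{equation}\label{HS}
\operatorname{tr}(O_z^*O_z)\ll D_np^{-n}\|Y\|_\infty^2 .
\end{equation}

The eigenspaces of $O_z^*O_z$ in $\mcS$ are stable under the stabilizer of $z$ in $\SL_n$. Up to conjugation and the automorphism $h\mapsto{}^th^{-1}$, both of which preserve $\St_n$, this stabilizer is $P_n\cap\SL_n$.

By the theory of derivatives \cite[\S13]{Zel}, the irreducible representations of $P_n$ are parametrized by the irreducible representations of the groups $G_j$ with $0\leq j<n$. The restriction of $\St_n$ to $P_n$ is the sum of the representations $\varrho_j$ attached to $\St_j$, and
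$$
\dim\varrho_j=D_j\prod_{j<i<n}(p^i-1)\gg D_np^{-j}.
$$
For $j\geq1$, no non-trivial twist $\varrho_j\otimes\chi$ is isomorphic to $\varrho_j$, so $\varrho_j$ stays irreducible on $P_n\cap\SL_n$. The representation $\varrho_0$ splits into at most $p-1$ pieces of equal dimension. Every eigenvalue of $O_z^*O_z$ on $\mcS$ therefore has multiplicity $\gg D_np^{1-n}$. With \eqref{HS}, this gives $\|O_z\|^2\ll p^{-1}\|Y\|_\infty^2$.
\end{proof}

\end{document}
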